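\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[De Giorgi argument for large planar solutions]{De Giorgi argument for large planar solutions of the non-cutoff Boltzmann equation with soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the non-cutoff Boltzmann equation with one periodic space variable and three velocity variables, for Maxwellian molecules and a range of soft potentials. We prove that every initial datum with finite mass, energy and entropy has a global renormalized solution which is bounded after a finite time. From then on the solution satisfies the equation in the sense of distributions, and it converges to a Maxwellian, uniformly on bounded sets of velocities. No smallness, higher moment, lower bound or pointwise hydrodynamic bound is assumed. The proof is a De Giorgi iteration in $L^1$, in which Kato's inequality replaces the energy estimate and the Bony functional replaces the averaging lemma.
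\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A dilute gas with planar symmetry is governed by
\begin{equation}\label{BE}
\partial_tF+v_1\partial_xF=Q(F,F),\qquad F(0,x,v)=F_0(x,v),
\end{equation}
where $F(t,x,v)\ge0$ is the density of particles with position $x\in\T=\R/\mathbb Z$ and velocity $v\in\R^3$. Equivalently, $F$ is a solution on $\T^3$ that depends on one space coordinate. Collisions are described by
\[
Q(G,F)(v)=\int_{\R^3}\int_{\mathbb S^2}B(v-v_*,\sigma)(G'_*F'-G_*F)\,d\sigma dv_*,
\]
with the following conventions.
\begin{enumerate}
\item Stars and primes indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
\item We always write $z=v-v_*=(z_1,z_\perp)\in\R\times\R^2$. The polar and azimuthal angles of $\sigma$ about $z$ are $\theta$ and $\varphi$.
\item Our {\bf assumptions on the kernel} are:
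\begin{itemize}
\item[\bf(A1)] $B=|z|^\gamma b(\cos\theta)$.
\item[\bf(A2)] $\mathcal K\theta^{-1-2s}\le\sin\theta\,b(\cos\theta)\le\mathcal K^{-1}\theta^{-1-2s}$ on $(0,\pi/2]$, for some $\mathcal K>0$.
\item[\bf(A3)] $0<s<\frac12$, \ $-\frac87s<\gamma\le0$ \ and \ $\nu:=\gamma+2s<\frac23$.
\item[\bf(A4)] $b=0$ for $\theta>\pi/2$, which the usual symmetrization always achieves.
\end{itemize}
\end{enumerate}

\begin{rmk}
A repulsive force $r^{-p}$ gives $\gamma=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$. In this case {\bf(A3)} means $\frac{27}7<p\le5$, so true Maxwellian molecules ($p=5$) are included.
\end{rmk}

\subsection{Basic properties and the notion of solution}\

\noindent$\bullet$ {\bf Conservation laws and entropy.} Formally, mass, momentum and energy are constant and $H(F)=\iint F\log F\,dvdx$ decreases. We assume only
\begin{equation}\label{data}
F_0\ge0,\qquad\iint F_0\,(1,v,|v|^2)\,dvdx=(1,0,3),\qquad H(F_0)<\infty .
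\end{equation}
The normalization is no restriction: it is reached by a Galilean transformation and a change of units, which multiplies $b$ by a constant. Put $\mu_\Theta=(2\pi\Theta)^{-3/2}e^{-|v|^2/2\Theta}$ and define $\Theta_0\in(0,1]$ by $H(\mu_{\Theta_0})=H(F_0)$.

\smallskip
\noindent$\bullet$ {\bf Renormalized solutions.} Following Alexandre and Villani \cite{AV}, a renormalized solution with defect measure is a weakly continuous function of time $F\ge0$, with constant mass and bounded energy and entropy, such that
\[
(\partial_t+v_1\partial_x)\beta(F)\ge\dot\beta(F)Q(F,F)\quad\text{in }\mathcal D'
\]
for all smooth concave $\beta$ with $\beta(0)=0$ and $0<\dot\beta(r)\le C/(1+r)$. The right side is defined in \cite[Section 3]{AV}.

\smallskip
\noindent$\bullet$ {\bf Scaling.} On the line, \eqref{BE} is invariant under $F\mapsto\lambda\kappa^{-3-\gamma}F(\lambda t,\lambda x/\kappa,v/\kappa)$, which multiplies the mass by $\kappa^{1-\gamma}$. So mass is critical for hard spheres ($\gamma=1$). For $\gamma<1$ the problem is supercritical even in one space dimension: a cold clump of gas can be strongly collisional and have arbitrarily small mass, energy and entropy.

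\subsection{Brief review of previous results}

Near a Maxwellian, global solutions of the non-cutoff equation were constructed in \cite{GS,AMUXY}. Perturbations that are only small in weighted $L^\infty$ spaces were treated by De Giorgi's method by Alonso, Morimoto, Sun and Yang \cite{AMSY} for hard potentials, and by Cao \cite{Cao} for soft potentials. The latter paper is our starting point. See \cite{SS,HST} for another approach and \cite{DS} for uniqueness.

For large data, the solutions of \cite{AV} are global but are not known to be bounded. The pointwise and regularity estimates of \cite{S,IS} assume pointwise control of the hydrodynamic fields, and the convergence theorem of \cite{DV} assumes uniform smoothness. Singularities can form for very hard potentials \cite{X}; the physical range is discussed in \cite{GHS}.

In one space dimension there is an additional estimate, found for discrete models by Tartar and Bony \cite{Bo} and extended to \eqref{BE} by Cercignani \cite{Ce1}. Cercignani used it to construct global weak solutions for Maxwellian molecules, with cutoff \cite{Ce2} and without \cite{Ce3}. These works give no pointwise bound. Global strong solutions are known for cutoff kernels that vanish at small relative speed \cite{BCP,W}, and Zhu \cite{Z} recently obtained unconditional pointwise bounds for hard spheres. We know of no global pointwise bound in the literature for general large solutions of \eqref{BE} with an inverse power law kernel.

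\subsection{Notations}
We set $\jp v=(1+|v|^2)^{1/2}$, $\BB_R=\{|v|\le R\}$ and $\TT=\partial_t+v_1\partial_x$. For a time interval $I$, $\|\cdot\|_{L^1(I)}$ is the norm of $L^1(I\times\T\times\R^3)$. From Section \ref{s2} on, $\iint$ means integration in $(v,v_*)$ and $\iiint$ integration in $(v,v_*,\sigma)$. Unless stated otherwise, constants $c,C$ depend only on $\gamma,s,\mathcal K$ and an upper bound for $H(F_0)$.

\subsection{Main results}

\begin{thm}\label{main}
Assume {\bf(A1)}--{\bf(A4)} and let $F_0$ satisfy \eqref{data}. Then \eqref{BE} has a global renormalized solution with defect measure $F$ with the following properties.
\begin{enumerate}
\item There is $T<\infty$ such that $F\in L^\infty([T,\infty)\times\T\times\R^3)$.
\item For $t>T$ the equation holds without renormalization or defect: for $\phi\in C_c^\infty((T,\infty)\times\T\times\R^3)$,
\[
\int F\,\TT\phi\,dvdxdt+\int BFF_*(\phi'-\phi)\,d\sigma dv_*dvdxdt=0,
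\]
and both integrals converge absolutely.
\item There is $\Theta_\infty\in[\Theta_0,1]$ such that, for all $R<\infty$ and $1\le q<\infty$, as $t\to\infty$,
\[
\|F(t)-\mu_{\Theta_\infty}\|_{L^\infty(\T\times\BB_R)}+\|F(t)-\mu_{\Theta_\infty}\|_{L^q_{x,v}}\to0,\qquad\|F(t)\|_{L^\infty_{x,v}}\to\|\mu_{\Theta_\infty}\|_{L^\infty}.
\]
\end{enumerate}
There is $\eta_0=\eta_0(\gamma,s,\mathcal K)>0$ such that one can take $T=1$ if $H(F_0)\le H(\mu_1)+\eta_0$.
\end{thm}

\noindent$\bullet$ \underline{\it Comments on the result.} The datum may be unbounded and may contain vacuum, and the Knudsen number is arbitrary. Thus, for planar flows and large times, the theorem gives an unweighted form of the $L^\infty$ bound of \cite{Cao} with no smallness assumption.

It does not settle the full regularity problem. We do not exclude singularities before $T$, and we prove neither uniqueness nor smoothness. For large data $T$ comes from a compactness argument. We also do not show that $\Theta_\infty=1$, that is, we do not exclude an escape of energy to large velocities. Planar symmetry is essential to the proof, and we do not claim that the range {\bf(A3)} is optimal.

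\subsection{Strategies and ideas of the proof}

By the $H$ theorem, the solution is eventually close in $L^1$ to a Maxwellian. The task is to pass from $L^1$ to $L^\infty$ when the collision frequency is bounded neither above nor below. The $L^2$ level set estimates of \cite{A,AMSY,Cao} cannot start, since the solution is not known to be in $L^2$. We use three observations.

First, Kato's inequality for $g=(F-K)_+$ gives
\[
\frac d{dt}\int g+\int BF_*\,g\,1_{\{F'\le K\}}\le CK\int1_{\{F>K\}}|v-v_*|^\gamma F_* .
\]
The dissipation counts collisions that take a particle out of $\{F>K\}$. The right side contains no product $gg_*$, so the supercritical self-interaction of cold clumps has disappeared. That a constant level produces only the error term of the cancellation lemma is familiar from \cite{S,GIS}. A different De Giorgi iteration in $L^1$, for uniformly elliptic kernels, appears in \cite{Lo}.

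Second, the velocity moments of level set functions satisfy balance laws with small sources. We apply the Bony functional to them, and not only to $F$. This bounds the overlap of two level sets at different values of $v_1$ by a superlinear power of the De Giorgi energy. A grazing collision changes $v_1$, so it either leaves the level set or is counted by this overlap.

Third, we iterate on lower and upper level sets together. At a point of vacuum a whole ball of velocities lies in a lower level set, so the same overlap estimate controls the mass located there. This replaces the lower bound on the density.

The last two restrictions in {\bf(A3)} come from large velocities, about which only the energy bound is known.

\subsection{Organization of the paper}
Section \ref{s2} introduces the approximate solutions and the known tools. Section \ref{s3} concerns the collision operator and Section \ref{s4} the level set functions. The iteration is carried out in Section \ref{s5}. Section \ref{s6} shows that its starting condition holds at large times, and Section \ref{s7} proves Theorem \ref{main}.

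\section{Preliminaries}\label{s2}

For $n\ge2$ let
\[
\Phi(z)=(|z|^2+n^{-2})^{\gamma/2},\qquad B_n=\Phi(z)\,b(\cos\theta)1_{\theta\ge1/n},
\]
so that $\jp z^\gamma\le\Phi\le|z|^\gamma$. From now on $Q$ denotes the operator with kernel $B_n$. We consider
\begin{equation}\label{app}
\TT f=\omega Q(f,f),\qquad\omega(t,x)=\Big(1+\frac1{N_n}\int f\,dv\Big)^{-1},\qquad N_n\ge n.
\end{equation}
The data $f_n(0)$ satisfy \eqref{data}, lie between two positive multiples of $\mu_1$, and converge to $F_0$ in $L^1$, with $H(f_n(0))\to H(F_0)$.

The right side of \eqref{app} is globally Lipschitz in $L^1$ and has linear growth in each norm $\|\jp v^k\cdot\|_{L^\infty}$. So there is a global solution $f_n$, these norms are locally bounded in time, and $f_n\ge c_ne^{-C_nt}\mu_1$. This justifies all the computations below. Mass, momentum and energy are conserved, $H(f_n)$ decreases, and
\begin{equation}\label{ent}
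\sup_t\int f_n|\log f_n|\,dvdx+\int_0^\infty\!\!\int_\T\omega D(f_n)\le C,\qquad D(f):=\iiint B_n\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2 .
\end{equation}

\begin{lem}[\cite{DL,AV}]\label{exist}
The numbers $N_n$ and the data can be chosen so that a subsequence of $f_n$ converges, weakly in $L^1$ on bounded time intervals, to a renormalized solution with defect measure $F$ of \eqref{BE}.
\end{lem}

Indeed, for a fixed kernel $B_n$ the solutions of the normalized equation converge weakly, along a subsequence, to a renormalized solution \cite{DL}. As $n\to\infty$, a subsequence of these converges to a renormalized solution with defect measure \cite{AV}. A diagonal choice gives the lemma. Both papers are written in the whole space, and their proofs apply unchanged on the torus.

We usually write $f$ for $f_n$. Constants never depend on $n$.

\begin{lem}[\cite{ADVW}]\label{cv}
For fixed $v_*$ and $\theta$, and $h\ge0$,
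\[
\int_{\R^3}\int_0^{2\pi}h(v')\,\frac{d\varphi}{2\pi}dv=\cos^{-3}(\theta/2)\int h\,dv.
\]
The same holds with the roles of $v$ and $v_*$ exchanged. Moreover there is an even function $S$ with $0\le S\le C\Phi$ such that
\[
\int B_n(h'_*-h_*)\,d\sigma dv_*=(S*h)(v),\qquad\int B_n(h'-h)\,d\sigma dv=(S*h)(v_*).
\]
In particular $Q(f,K)=K\,S*f$ for a constant $K$.
\end{lem}

The next lemma is used only for compactness, in Sections \ref{s6} and \ref{s7}.

\begin{lem}[Velocity averaging, \cite{PS}]\label{avg}
Let $I$ be a bounded interval and let $h_k$ be bounded in $L^\infty(I\times\T\times\R^3)$. Suppose that for each $R$ there is a sequence $A_k$, bounded in $L^1(I\times\T)$, with $|\int\phi\,\TT h_k\,dv|\le\|\phi\|_{C^1}A_k$ for all $\phi\in C^1_c(\BB_R)$. Then $\int\phi h_k\,dv$ is relatively compact in $L^1(I\times\T)$ for every $\phi\in C_c(\R^3)$.
\end{lem}

We need the estimate of Bony and Cercignani \cite{Bo,Ce1} with source terms. Given $I$, put
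\[
N(h)=\sup_{t\in I}\Big\|\int h\,dv\Big\|_{L^1(\T)}+\Big\|\int\TT h\,dv\Big\|_{L^1(I\times\T)},\qquad[h]=\int_\T h\,dx .
\]

\begin{lem}\label{bony}
Let $h,k,\TT h,\TT k$ be bounded and rapidly decreasing in $v$, and let $\psi=\psi(v_1)$ be Lipschitz. Then
\[
\int_{I\times\T}\iint z_1(\psi-\psi_*)hk_*\le\int_I\iint z_1(\psi-\psi_*)[h][k]_*+2N(\psi h)N(k)+2N(h)N(\psi k).
\]
\end{lem}

\begin{proof}
Let $\varsigma$ be the periodic function equal to $\frac12-x$ on $(0,1)$, so that $\partial_x\varsigma=\delta_0-1$. Suppose $\partial_t\rho_i+\partial_xj_i=s_i$ for $i=1,2$, with all functions bounded. The time derivative of $\int_{\T^2}\varsigma(x-y)\rho_1(x)\rho_2(y)$ is
\[
\int_\T(j_1\rho_2-\rho_1j_2)-\big([j_1][\rho_2]-[\rho_1][j_2]\big)+\int_{\T^2}\varsigma(x-y)\big(s_1(x)\rho_2(y)+\rho_1(x)s_2(y)\big).
\]
Integrate over $I$, first with $(\rho_1,\rho_2)=(\int\psi h\,dv,\int k\,dv)$ and then with $(\int h\,dv,\int\psi k\,dv)$. Subtract the two identities and use $|\varsigma|\le\frac12$.
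\end{proof}

\section{Estimates for the collision operator}\label{s3}

We begin with upper bounds. Let $\A(t,x,v)=\int\Phi(z)\jp z^{2s}f_*\,dv_*$.

\begin{lem}\label{upper}
For $g,h\ge0$ and a function $\phi(v)$,
\begin{gather}
|Q(f,\phi)|\le C\|\phi\|_{W^{1,\infty}}\A,\qquad\Big|\int\phi\,Q(f,h)\,dv\Big|\le C\|\phi\|_{W^{1,\infty}}\int h\A\,dv,\label{u1}\\
\Big|\int\phi\,Q(g,h)\,dv\Big|\le C\|\nabla\phi\|_\infty\iint\Phi|z|g_*h,\qquad\Big|\int\phi\,Q(h,h)\,dv\Big|\le C\|\nabla^2\phi\|_\infty\iint\Phi|z|^2hh_*.\label{u2}
\end{gather}
If $\phi\in C_c^1(\BB_R)$, then
\begin{equation}\label{u3}
\int B|\phi'-\phi|\,d\sigma dv\le C_R\|\phi\|_{C^1}\jp{v_*}^\nu .
\end{equation}
\end{lem}

\begin{proof}
We have $|v'-v|\le|z|\theta$. Since $s<\frac12$, we also have $\int b\,\theta\,d\sigma\le C$ and $\int b\min(1,|z|\theta)\,d\sigma\le C\jp z^{2s}$. The first bound in \eqref{u1} follows from
\[
Q(f,\phi)=\int B_nf'_*(\phi'-\phi)\,d\sigma dv_*+\phi\,S*f
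\]
and Lemma \ref{cv}. The next two bounds follow from $\int\phi\,Q(g,h)\,dv=\iiint B_ng_*h(\phi'-\phi)$. When $g=h$ we may replace $\phi'-\phi$ by $\frac12\Delta\phi$, where
\begin{equation}\label{Delta}
\Delta\phi:=\phi'+\phi'_*-\phi-\phi_*,\qquad|\Delta\phi|\le\|\nabla^2\phi\|_\infty|z|^2\theta .
\end{equation}
The inequality holds because $\Delta\phi$ is a mixed second difference on a rectangle with sides $|z|\sin\frac\theta2$ and $|z|\cos\frac\theta2$. In \eqref{u3} one of $v,v'$ lies in $\BB_R$, and Lemma \ref{cv} bounds the integral by $C\|\phi\|_{C^1}\int_{\BB_R}|z|^\gamma\jp z^{2s}dv$.
\end{proof}

The following quadratic bounds are in the spirit of \cite{Ce1,Ce2,Ce3}.

\begin{lem}\label{quad}
If $|I|\le2$, then
\begin{equation}\label{X}
\int_{I\times\T}\omega\iint_{|z|>1}\Phi|z|^2ff_*\le C,\qquad\int_{I\times\T}\omega\Big|\int\phi\,Q(f,f)\,dv\Big|\le C\|\nabla^2\phi\|_\infty .
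\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{bony} with $h=k=f$ and $\psi=v_1$ gives $\int_{I\times\T}Y\le C$, where $Y=\iint z_1^2ff_*$. Put $\mathfrak d=|\sqrt{f'f'_*}-\sqrt{ff_*}|$ and $z'=v'-v'_*$. The mean of $(z_1')^2$ over $\varphi$ is
\begin{equation}\label{mean}
z_1^2\cos^2\theta+\tfrac12|z_\perp|^2\sin^2\theta=z_1^2+\tfrac12(|z|^2-3z_1^2)\sin^2\theta .
\end{equation}
Its average over $\theta\in[\frac\pi4,\frac\pi2]$ is at least $c|z|^2$. Using $ff_*\le2f'f'_*+2\mathfrak d^2$ and the pre-post collisional change of variables, we get
\[
\iint_{|z|\le1}|z|^2ff_*\le C(Y+D(f)).
\]
Now $|f'f'_*-ff_*|\le\mathfrak d^2+2\mathfrak d\sqrt{ff_*}$. By \eqref{Delta}, the collisions with $|z|\le1$ contribute to $\int\phi\,Q(f,f)\,dv$ at most
\begin{equation}\label{small}
C\|\nabla^2\phi\|_\infty\iiint_{|z|\le1}B_n\big(\mathfrak d^2+\theta^2|z|^4ff_*\big)\le C\|\nabla^2\phi\|_\infty(Y+D(f))
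\end{equation}
in absolute value.

For $\phi=v_1^2$, by \eqref{mean}, the collisions with $|z|>1$ contribute
\[
\frac18\Big(\int_{\theta\ge1/n}b\sin^2\theta\,d\sigma\Big)\iint_{|z|>1}\Phi\,(|z|^2-3z_1^2)ff_* .
\]
Here $\Phi\le1$. Since $\int v_1^2f\,dvdx\le3$, integrating the equation against $v_1^2$ gives the first bound in \eqref{X}. The second follows from the first, \eqref{Delta} and \eqref{small}.
\end{proof}

The role of a coercivity estimate is played by Kato's inequality, with its remainder kept.

\begin{lem}\label{kato}
Let $h(v)$ be bounded, with $E=\{h>0\}$ bounded, and let $u=h_+$. Then
\[
1_E\,Q(f,h)=Q(f,u)-\Gamma,\qquad\Gamma\ge0,\qquad\int\Gamma\,dv\ge\iiint B_nf_*\,u\,1_{v'\notin E}.
\]
\end{lem}

\begin{proof}
The loss terms of $1_EQ(f,h)$ and $Q(f,u)$ agree. Hence
\[
\Gamma=\int B_nf'_*\big(u'-1_E(v)h'\big)\,d\sigma dv_*\ge1_{v\notin E}\int B_nf'_*u'\,d\sigma dv_* .
\]
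Integrate in $v$ and exchange pre- and post-collisional velocities.
\end{proof}

To use the remainder we need to know where $v'$ lands. For $\frac1n\le\vartheta\le\frac\pi4$, let $\PP_\vartheta$ be the uniform probability on $(\theta,\varphi)\in[\vartheta,2\vartheta]\times[0,2\pi]$. By {\bf(A2)},
\begin{equation}\label{rate}
B_n\,d\sigma\ge c\,\Phi\,\vartheta^{-2s}\,d\PP_\vartheta .
\end{equation}

\begin{lem}\label{geo}
There is an absolute constant $c_0\in(0,1)$ such that
\begin{equation}\label{g1}
\PP_\vartheta\big(|v'_1-v_1|\ge c_0(\vartheta^2|z|+\vartheta|z_\perp|)\big)\ge\tfrac13 .
\end{equation}
For every measurable $A\subset\R^3$,
\begin{equation}\label{g2}
\int_{\R^3}\PP_\vartheta(v'\in A)\,dv_*\le C\vartheta^{-3}|A|,\qquad\int_{\BB_1}\PP_\vartheta(v'\in A)\,dv_*\le C\jp v^{-2}\vartheta^{-3}|A| .
\end{equation}
\end{lem}

\begin{proof}
With a suitable origin for $\varphi$,
\[
2(v'_1-v_1)=-(1-\cos\theta)z_1+|z_\perp|\sin\theta\cos\varphi .
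\]
With probability at least $\frac13$ the two terms have the same sign and $|\cos\varphi|\ge\frac12$. This proves \eqref{g1}.

Fix $v$ and $\theta$. The measure $dv_*d\varphi/2\pi$ is invariant under rotations about $v$, and $|v'-v|=|z|\sin\frac\theta2$. So its image under $v'$ is $\sin^{-3}(\frac\theta2)\,dv'$, which gives the first bound in \eqref{g2}. Moreover, given $v'$, the point $v_*$ is uniformly distributed on a circle of radius $|z|\cos\frac\theta2$, where $|z|=|v'-v|/\sin\frac\theta2$.

For the second bound we may assume $|v|\ge4$. The circle meets $\BB_1$ only if $\big||z|-|v|\big|\le1$. For given $v'$, this confines $\theta$ to a fraction $C/|v|$ of $[\vartheta,2\vartheta]$. For such $\theta$, at most a fraction $C/|v|$ of the circle lies in $\BB_1$.
\end{proof}

\section{Estimates for the level set functions}\label{s4}

Call $\epsilon>0$ and $L\ge1$ \emph{admissible} if, for all $\Theta\in[\Theta_0,1]$,
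\[
\mu_\Theta\ge3\epsilon\ \text{ on }\BB_1,\qquad\mu_\Theta\le\epsilon\ \text{ outside }\BB_L .
\]
Every small $\epsilon$ is admissible with every sufficiently large $L$. In this section and the next we fix an admissible pair, a time $\tau\ge0$, and $M=\mu_\Theta$ with $\Theta\in[\Theta_0,1]$. Constants may depend on $\epsilon$ and $L$, but not on $\tau$ or $\Theta$. At step $j$ of the iteration, $A\lesssim A'$ means $A\le C^{j+1}A'$.

For $j\ge0$ define
\begin{gather*}
I_j=[\tau+1-2^{-j},\tau+2],\qquad\epsilon_j=(2-2^{-j})\epsilon,\qquad K_j=M(0)+\epsilon_j,\qquad\bar f_j=\min(f,K_j),\\
G_j^-=(M-\epsilon_j)_+,\qquad G_j^+=M+2\epsilon_j+M(0)\min\big(1,(|v|-L)_+\big).
\end{gather*}
We use three level set functions,
\[
u_j^0=(f-K_j)_+,\qquad u_j^+=(\bar f_j-G_j^+)_+,\qquad u_j^-=(G_j^--\bar f_j)_+,
\]
and put $E_j^\iota=\{u_j^\iota>0\}$ for $\iota\in\{0,+,-\}$. The functions $u_j^\pm$ are bounded by $C$ and supported in $\BB_{L+1}$. The definitions give
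\begin{equation}\label{gap}
u_{j+1}^\iota\le u_j^\iota,\qquad1_{E^\iota_{j+1}}\le2^{j+1}\epsilon^{-1}u_j^\iota .
\end{equation}

By Lemmas \ref{cv} and \ref{kato},
\begin{align}
\TT u_j^0&=\omega Q(f,u_j^0)-r_j,\qquad r_j:=\Gamma_j^0-\omega K_j1_{E_j^0}\,S*f,\label{e0}\\
\TT\bar f_j&=\omega Q(f,\bar f_j)+r_j,\label{ebar}\\
\TT u_j^\pm&=\omega Q(f,u_j^\pm)-\Gamma_j^\pm\pm1_{E_j^\pm}\big(\omega Q(f,G_j^\pm)+r_j\big),\label{epm}
\end{align}
where $\Gamma_j^\iota\ge0$ and
\begin{equation}\label{exit}
\int\Gamma_j^\iota\,dv\ge\int e_j^\iota\,dv,\qquad e_j^\iota:=\omega\,u_j^\iota\int B_nf_*1_{v'\notin E_j^\iota}\,d\sigma dv_* .
\end{equation}
Let $\Sigma_j=\omega1_{E_j^0}\,\Phi*f+\omega(1_{E_j^+}+1_{E_j^-})\A$. The energy functional and the mass at step $j$ are
\[
\EE_j=\sum_\iota\Big(\sup_{t\in I_j}\|u_j^\iota\|_{L^1_{x,v}}+\|\Gamma_j^\iota\|_{L^1(I_j)}\Big)+\|\Sigma_j\|_{L^1(I_j)},\qquad m_j=\sum_\iota\|u_j^\iota\|_{L^1(I_j)} .
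\]

\begin{lem}\label{energy}
For $j\ge0$ and $R\ge2L+2$,
\begin{equation}\label{en}
\EE_{j+1}\lesssim R^4m_j+J_j^0+J_j^++J_j^-,
\end{equation}
where
\[
J_j^0=\int_{I_j\times\T}\omega\iint_{|z|>R}\Phi\,u_j^0\,\bar f_{j*},\qquad J_j^\pm=\int_{I_j\times\T}\omega\iint_{|v_*|>R}u_j^\pm\,|v_*|^\nu f_* .
\]
Moreover $J_j^\iota\le C/R$.
\end{lem}

\begin{proof}
Choose $t_0\in I_j\setminus I_{j+1}$ with $\sum_\iota\|u^\iota_{j+1}(t_0)\|_{L^1}\le2^{j+1}m_j$. Integrate \eqref{e0}, and then \eqref{epm}, at level $j+1$, starting from $t_0$. Since $\int Q(f,u)\,dv=0$, the first bound in \eqref{u1} gives
\[
\EE_{j+1}\lesssim m_j+\|\Sigma_{j+1}\|_{L^1(I_j)} .
\]
On $E^0_{j+1}$ we have $\bar f_j=K_j$. Together with \eqref{gap} and $f=\bar f_j+u_j^0$, this gives
\begin{equation}\label{sym}
1_{E^0_{j+1}}(v)f_*\lesssim u_j^0\,\bar f_{j*}+\bar f_j\,u^0_{j*}.
\end{equation}
The two terms have the same integral against $\Phi$. The region $|z|\le R$ contributes at most $CR^3m_j$, and the rest is $J_j^0$.

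In the term $1_{E^\pm_{j+1}}\A$ we have $|v|\le L+1$. If $|v_*|\le R$, then $\jp z^{2s}\le CR$ and $f_*\le K_j+u^0_{j*}$, so the contribution is $\lesssim R^4m_j$. If $|v_*|>R$, then $\Phi\jp z^{2s}\le C|v_*|^\nu$, and the contribution is $\lesssim J_j^\pm$.

Finally $J_j^0\le CR^{-2}$ by \eqref{X}, and $J_j^\pm\le CR^{\nu-2}$ by the energy bound.
\end{proof}

We next estimate how much the level sets overlap in space.

\begin{lem}\label{inter}
Suppose $\EE_j\le U\le1$, and put $W=U^{-1/4}$. Then, for all $\iota,\iota'$,
\begin{gather}
\int_{I_j\times\T}\iint z_1^2\,u_j^0u_{j*}^0\le CU,\label{B1}\\
\int_{I_j\times\T}\iint_{|v_*|\le W}\min(1,z_1^2)\,u_j^\iota u_{j*}^{\iota'}\le CU^{6/5},\label{B2}\\
\int_{I_j\times\T}\iint_{|z_1|\ge\delta}u_j^\pm\jp{v_*}^{2/3}f_*\le C\delta^{-2}U\qquad(0<\delta\le1).\label{B3}
\end{gather}
\end{lem}

\begin{proof}
We drop the index $j$. Let $\psi=W\tanh(v_1/W)$, and let $a$ denote one of $1,v_1,\psi$.

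\emph{Step 1: sources.} Choose $\chi_0\in C_c^2(\BB_2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $\BB_1$. Put $\chi(v)=\chi_0(Uv)$ and $w=f-\chi\bar f$. Then $u^0\le w\le f$ and $w\le u^0+f1_{|v|\ge1/U}$. By the energy bound and the Cauchy--Schwarz inequality, for $t\in I$,
\begin{equation}\label{wm}
\|w\|_{L^1}\le CU,\qquad\||v|w\|_{L^1}\le CU^{1/2},\qquad\||v|^2w\|_{L^1}\le3 .
\end{equation}
By \eqref{ebar},
\[
\TT w=\omega Q(f,f)-\chi\omega Q(\bar f,\bar f)-\chi\omega Q(u^0,\bar f)-\chi r,\qquad\|r\|_{L^1(I)}\le CU .
\]
We use $\bar f\le C$ for small $|z|$ and \eqref{X} for large $|z|$, splitting at $|z|=1$ and at $|z|=U^{-1/5}$ respectively. This gives
\[
\int_{I\times\T}\omega\iint\Phi|z|^2\bar f\bar f_*\le C,\qquad\int_{I\times\T}\omega\iint\Phi|z|u^0_*\bar f\le CU^{-4/5}U+CU^{1/5}\le CU^{1/5}.
\]
Hence, by \eqref{u2} and \eqref{X},
\[
\Big\|\int a\,\TT w\,dv\Big\|_{L^1(I\times\T)}\le C\big(\|\nabla^2a\|_\infty+\|\nabla^2(a\chi)\|_\infty+U^{1/5}\|\nabla(a\chi)\|_\infty+U\|a\chi\|_\infty\big).
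\]
With \eqref{wm}, the three choices of $a$ yield
\[
N(w)\le CU,\qquad N(v_1w)\le C,\qquad N(\psi w)\le CU^{1/5}.
\]
Since $u^\pm$ is supported in $\BB_{L+1}$, in $\int a\,\TT u^\pm dv$ we may multiply $a$ by a fixed cutoff function. Then \eqref{epm}, \eqref{u1} and $u^\pm\le C1_{E^\pm}$ give $N(au^\pm)\le CU$.

\emph{Step 2: proof of \eqref{B1} and \eqref{B2}.} For \eqref{B1}, apply Lemma \ref{bony} with $h=k=w$ and the function $v_1$, and use \eqref{wm}.

For \eqref{B2}, apply it with $h=k=w+u^++u^-$ and the function $\psi$. We have $0\le z_1(\psi-\psi_*)\le2W(|v|+|v_*|)$. So the first term on the right is at most $CWU^{3/2}=CU^{5/4}$, and the others are at most $CU^{6/5}$. On the left, $z_1(\psi-\psi_*)\ge c\min(1,z_1^2)$ when $|v_*|\le W$.

\emph{Step 3: proof of \eqref{B3}.} Let
\[
\Lambda=\jp v^{2/3},\qquad\alpha=\frac{\Lambda^3}{\Lambda^2+v_1^2},\qquad\text{so that}\qquad\jp v^{2/3}\le(1+v_1^2)\alpha\le\jp v^2 .
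\]
As functions of $(v_1,\Lambda)$, $\alpha$ and $v_1\alpha$ are smooth away from the origin and homogeneous of degrees $1$ and $2$. Since $\Lambda\ge1$, $|\nabla\Lambda|\le C$ and $|\nabla^2\Lambda|\le C\jp v^{-1}$, both have bounded Hessians in $v$. By \eqref{X}, $N(\alpha f)+N(v_1\alpha f)\le C$. Lemma \ref{bony} with $h=u^\pm$, $k=\alpha f$ and the function $v_1$ then gives
\[
\int_{I\times\T}\iint z_1^2\,u^\pm\alpha_*f_*\le CU .
\]
If $|v|\le L+1$ and $|z_1|\ge\delta$, then $1+v_{*1}^2\le C\delta^{-2}z_1^2$, and \eqref{B3} follows.
\end{proof}

\section{The $L^\infty$ estimate}\label{s5}

In the next two lemmas we assume that
\begin{equation}\label{hyp}
j\ge2,\qquad\EE_{j-1}+\EE_j\le U\le U_*,\qquad n\ge n_0(U),
\end{equation}
where $U_*$ is a small constant and $n_0(U)$ is large. This ensures in particular that all angles $\vartheta$ used below lie in $[\frac1n,\frac\pi4]$. By \eqref{exit}, $\|e_j^\iota\|_{L^1(I_j)}\le U$. By \eqref{gap}, $u_j^\iota+1_{E_j^\iota}\lesssim u^\iota_{j-1}$, so Lemma \ref{inter} at level $j-1$ applies to both $u_j^\iota$ and $1_{E_j^\iota}$.

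\begin{lem}\label{mass}
There is $c_1>0$ such that \eqref{hyp} implies $m_j\lesssim U^{1+c_1}$.
\end{lem}

\begin{proof}
Fix $\iota$ and write $u,E,e$ for $u_j^\iota,E_j^\iota,e_j^\iota$. The set where $\omega<\frac12$ has measure at most $2/n$ in $I_j\times\T$. By \eqref{ent} and the energy bound, the integral of $u$ over $\{\omega<\frac12\}\cup\{|v|>n\}$ is at most $U^2$ for large $n$. We discard this region.

\emph{Step 1: points close to vacuum.} Suppose that $f(t,x,\cdot)<\epsilon$ on at least half of $\BB_1$. Since $G_j^-\ge\epsilon$ on $\BB_1$, this half lies in $E_j^-$. Hence, for every $v$,
\[
\int_{\BB_1}\min(1,z_1^2)1_{E_j^-}(v_*)\,dv_*\ge c .
\]
By \eqref{B2}, such points $(t,x)$ contribute $\lesssim U^{6/5}$ to the integral of $u$.

\emph{Step 2: a pointwise inequality.} At the other points, for every $v$, the set
\[
\mathcal G=\{v_*\in\BB_1:\ f_*\ge\epsilon,\ |z|\ge\tfrac12\}
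\]
has measure at least $\frac38|\BB_1|$. On $\mathcal G$ we have $|z|\ge c\jp v$, $\Phi\ge c\jp v^\gamma$ and $|v'|\le|v|+1$. By \eqref{g1},
\[
\tfrac13\le\PP_\vartheta(v'\notin E)+\PP_\vartheta(v'\in A_v),\qquad A_v=\{y\in E:\ |y_1-v_1|\ge c\vartheta^2\jp v,\ |y|\le|v|+1\}.
\]
Multiply by $u(v)$ and integrate over $\mathcal G$. Using \eqref{rate} and the second bound in \eqref{g2}, we obtain
\begin{equation}\label{key}
u(v)\le C\jp v^{-\gamma}\vartheta^{2s}e(v)+C\jp v^{-2}\vartheta^{-3}u(v)|A_v| .
\end{equation}
The angle $\vartheta$ may depend on $v$. Let $V=U^{-s/50}$. For small $U_*$ we have $L+1\le V\le W-1$.

\emph{Step 3: $|v|\le V$.} Take $\vartheta=U^{1/50}$. We have $\jp v^{-\gamma}\le2V$ and
\[
|A_v|\le C\vartheta^{-4}\int_{\BB_W}\min(1,z_1^2)1_E(v_*)\,dv_* .
\]
By \eqref{key} and \eqref{B2}, these velocities contribute
\[
\lesssim V\vartheta^{2s}U+\vartheta^{-7}U^{6/5}=U^{1+s/50}+U^{1+3/50}.
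\]

\emph{Step 4: $V<|v|\le n$.} Only $\iota=0$ occurs. Since $\gamma>-\frac87s$, we can fix $\kappa$ with $\frac{|\gamma|}{2s}<\kappa<\frac47$. Take $\vartheta=|v|^{-\kappa}$. Now
\[
|A_v|\le C|v|^{-2}\vartheta^{-4}\int z_1^2\,1_E(v_*)\,dv_* .
\]
By \eqref{key} and \eqref{B1}, these velocities contribute $\lesssim\big(V^{-(2s\kappa+\gamma)}+V^{-(4-7\kappa)}\big)U$. Both $2s\kappa+\gamma$ and $4-7\kappa$ are positive.
\end{proof}

\begin{lem}\label{far}
Let $R=U^{-c_1/8}$. There is $c_2>0$ such that \eqref{hyp} implies $J_j^0+J_j^++J_j^-\lesssim U^{1+c_2}$.
\end{lem}

\begin{proof}
\emph{The term $J_j^0$.} Write $u=u_j^0$, $E=E_j^0$, and take $\vartheta=R^{-1/7}$. If $|z|>R$, then \eqref{g1} and $\bar f_j\le\min(f,C)$ give
\[
\bar f_{j*}\le3f_*\PP_\vartheta(v'\notin E)+C\,\PP_\vartheta\big(v'\in E,\ |v_1'-v_1|\ge c_0\vartheta^2R\big).
\]
Multiply by $\omega\Phi u$ and integrate. For the first term use \eqref{rate}. For the second use $\Phi\le1$, the first bound in \eqref{g2}, and \eqref{B1}. We get
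\[
J_j^0\le C\vartheta^{2s}U+C\vartheta^{-7}R^{-2}\int_{I_j\times\T}\iint z_1^2\,u\,1_E(v_*)\lesssim(R^{-2s/7}+R^{-1})U .
\]

\emph{The terms $J_j^\pm$.} Write $u=u_j^\pm$, $E=E_j^\pm$, and put
\[
\varrho=R^{-(2/3-\nu)/4},\qquad\delta=c_0\varrho/4 .
\]
The region $|v_*|>n\varrho$ contributes at most $C(n\varrho)^{\nu-2}\le U^2$. For $R<|v_*|\le n\varrho$ take $\vartheta=\varrho/|v_*|$.

Let $|v|\le L+1$, so that $|v_*|/2\le|z|\le2|v_*|$. If $|z_1|<\delta$, then $|z_\perp|\ge|v_*|/2$, since $R$ is large. By \eqref{g1}, with probability at least $\frac13$ we then have $|v_1'-v_1|\ge2\delta$, and hence $|v_1'-v_{*1}|\ge\delta$. As $u\le C$, in all cases
\[
u(v)\le u(v)1_{|z_1|\ge\delta}+3u(v)\PP_\vartheta(v'\notin E)+C\,\PP_\vartheta\big(v'\in E,\ |v'_1-v_{*1}|\ge\delta\big).
\]
Multiply by $\omega|v_*|^\nu f_*$ and integrate. Since $|v_*|^\nu\le C\varrho^{2s}\Phi\vartheta^{-2s}$, the middle term gives at most $C\varrho^{2s}U$ by \eqref{rate}. In the last term $\vartheta$ does not depend on $v$, so Lemma \ref{cv} bounds its integral in $v$ by $C\int1_E1_{|z_1|\ge\delta}\,dv$. The first and last terms are therefore controlled by \eqref{B3}, and
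\[
J_j^\pm\lesssim U^2+\varrho^{2s}U+\varrho^{-2}R^{\nu-2/3}U=U^2+(\varrho^{2s}+\varrho^2)U .
\]
Since $\nu<\frac23$, $\varrho$ is a positive power of $U$.
\end{proof}

We can now pass from $L^1$ to $L^\infty$.

\begin{thm}\label{DG}
For every admissible $(\epsilon,L)$ there is $\eta>0$ with the following property. Suppose that $\tau\ge0$, $\Theta\in[\Theta_0,1]$ and
\[
\limsup_{n\to\infty}\|f_n-\mu_\Theta\|_{L^1([\tau,\tau+2])}<\eta .
\]
Then
\begin{equation}\label{van}
\sup_{t\in[\tau+1,\tau+2]}\big\|(f_n(t)-\mu_\Theta(0)-2\epsilon)_+\big\|_{L^1_{x,v}}\to0,
\end{equation}
and for $t\in[\tau+1,\tau+2]$ the limit $F$ satisfies
\begin{equation}\label{bounds}
F\le\mu_\Theta(0)+2\epsilon\ \text{ on }\T\times\R^3,\qquad|F-\mu_\Theta|\le4\epsilon\ \text{ on }\T\times\BB_L .
\end{equation}
\end{thm}

\begin{proof}
By Lemmas \ref{energy}, \ref{mass} and \ref{far}, there are $c_3>0$ and $C_1>1$ such that \eqref{hyp} implies
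\[
\EE_{j+1}\le C_1^jU^{1+c_3}.
\]
Let $q=C_1^{-1/c_3}$. Choose $\eta_1\le U_*/2$ with $C_1(2\eta_1)^{1+c_3}\le\eta_1q^2$. We claim that, for each $j\ge1$, $\EE_j\le\eta_1q^j$ for all large $n$.

Each $u_0^\iota$ is at most $|f-M|$, so $m_1\le m_0\le3\eta$ for large $n$. Lemma \ref{energy} gives $\EE_1+\EE_2\le C(R^4\eta+R^{-1})$. Choosing $R$ large and then $\eta$ small proves the claim for $j=1,2$. If it holds for $j-1$ and $j$, take $U=2\eta_1q^{j-1}$. Then, for large $n$,
\[
\EE_{j+1}\le C_1(2\eta_1)^{1+c_3}q^{j-1}\le\eta_1q^{j+1},
\]
which proves the claim.

For every $j$ we have
\[
(f-M(0)-2\epsilon)_+\le u_j^0,\qquad(M-2\epsilon-f)_+\le u_j^-,\qquad(f-M-4\epsilon)_+1_{\BB_L}\le u_j^0+u_j^+ .
\]
Let $n\to\infty$ and then $j\to\infty$. The three left sides tend to zero in $L^1_{x,v}$, uniformly on $[\tau+1,\tau+2]$. This is \eqref{van}. The bounds \eqref{bounds} follow by weak convergence and the weak continuity of $F$ in time.
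\end{proof}

\section{Relaxation in $L^1$}\label{s6}

We now verify the hypothesis of Theorem \ref{DG} at large times. The argument is that of Desvillettes \cite{D} and Lions \cite{Li}, with the renormalized form of \cite{AV}.

\begin{lem}\label{relax}
After passing to a subsequence in $n$, there are $\Theta(\tau)\in[\Theta_0,1]$, $\tau\in\mathbb N$, such that
\[
\lim_{\tau\to\infty}\limsup_{n\to\infty}\|f_n-\mu_{\Theta(\tau)}\|_{L^1([\tau,\tau+2])}=0 .
\]
\end{lem}

\begin{proof}
For each $n$ and $\tau$, choose $\Theta\in[\Theta_0,1]$ minimizing the distance from $f_n$ to $\mu_\Theta$ in $L^1([\tau,\tau+2])$. By a diagonal extraction we may assume that, for each $\tau$, these minimizers converge to some $\Theta(\tau)$ and the numbers $\int_\tau^{\tau+2}\int_\T\omega D(f_n)$ converge. By \eqref{ent} the latter limits are summable in $\tau$.

It therefore suffices to prove the following statement. Let $I=[0,2]$ and $h_k=f_{n_k}(\tau_k+\cdot)$, with $n_k\to\infty$ and $\int_{I\times\T}\omega D(h_k)\to0$. Then a subsequence of $h_k$ converges in $L^1(I)$ to some $\mu_\Theta$ with $\Theta\in[\Theta_0,1]$.

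\emph{Step 1: the limit is transported freely.} Write $f=h_k$. Fix $\delta>0$ and $R$, on which constants may depend in this step. Let $\beta(r)=r/(1+\delta r)$ and
\[
P=\frac{\delta(f-f')^2}{(1+\delta f)(1+\delta f')^2}=\beta(f')+\dot\beta(f')(f-f')-\beta(f).
\]
By Lemma \ref{cv}, for $\phi\in C_c^1(\R^3)$,
\[
\int\phi\,\dot\beta(f)Q(f,f)\,dv=\iiint B_nf_*\beta(f)(\phi'-\phi)+\int\phi\,(f\dot\beta(f)-\beta(f))\,S*f\,dv+\iiint B_nf_*\phi'P .
\]
By \eqref{u3}, the first two terms on the right are bounded by $C_\phi\int\jp vf\,dv$. Take $\phi\ge1_{\BB_R}$ and integrate the equation for $\beta(f)$. This shows that $\omega\iiint B_nf_*1_{\BB_R}(v')P$ is bounded in $L^1(I\times\T)$.

Now let $\phi\in C_c^1(\BB_R)$ with $\|\phi\|_{C^1}\le1$, and put $\xi=\phi\,\dot\beta(f)$. By symmetry and the Cauchy--Schwarz inequality,
\begin{align*}
\Big|\int\xi\,Q(f,f)\,dv\Big|&\le\iiint_{f\le f'}B_n|f'f'_*-ff_*||\xi-\xi'|\\
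&\le CD(f)+2D(f)^{1/2}\Big(\iiint_{f\le f'}B_nff_*(\xi-\xi')^2\Big)^{1/2}.
\end{align*}
For $f\le f'$ we have $f(\xi-\xi')^2\le C|\phi-\phi'|+C1_{\BB_R}(v')P$. By \eqref{u3} and the previous bound, $|\int\phi\,\TT\beta(h_k)\,dv|\le A_k$, where $A_k$ is independent of $\phi$ and tends to zero in $L^1(I\times\T)$.

By \eqref{ent}, $h_k-\beta(h_k)\to0$ in $L^1$ as $\delta\to0$, uniformly in $k$. So along a subsequence $h_k\rightharpoonup h$ in $L^1$, with $\TT h=0$. By Lemma \ref{avg} the velocity averages converge strongly.

\emph{Step 2: strong convergence.} After a further extraction, at almost every $(t,x)$ we have $\omega\to1$, $D(h_k)\to0$, and $\int\phi h_k\,dv\to\int\phi h\,dv$ for a countable dense family of $\phi\in C_c$. For $\lambda>0$ let $\Omega_k$ be the set where $\int(\jp v^2+|\log h_k|)h_k\,dv\le\lambda$. Its complement has measure at most $C/\lambda$.

Fix such a point which lies in infinitely many $\Omega_k$, and restrict to these $k$. Then $h_k\rightharpoonup h$ in $L^1_v$. Let $Q_\flat^\pm$ be the gain and loss terms for the kernel $\jp z^\gamma1_{\pi/4\le\theta\le\pi/2}\le CB_n$. Since $D(h_k)\to0$,
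\[
Q_\flat^+(h_k,h_k)-Q_\flat^-(h_k,h_k)\to0\quad\text{in }L^1_v .
\]
The gain term maps functions with a common bound and a common compact support to a bounded set of $H^1$ \cite{Li,BD}. By truncation, $Q_\flat^+(h_k,h_k)$ is relatively compact in $L^1_v$. The loss term is $c\,h_k(\jp\cdot^\gamma*h_k)$, and unless $h=0$ the last factor converges locally uniformly to a positive function. In either case $h_k\to h$ in $L^1_v$. By Fatou's lemma, $h'h'_*=hh_*$ for $\theta\in[\frac\pi4,\frac\pi2]$, and hence for all $\theta$. So $h(t,x,\cdot)$ is a Maxwellian or zero.

Since $\lambda$ is arbitrary, this holds at almost every $(t,x)$, and $\|h_k-h\|_{L^1_v}\to0$ in measure. By uniform integrability, $h_k\to h$ in $L^1(I)$.

\emph{Step 3: identification.} A local Maxwellian that solves $\TT h=0$ on the torus is independent of $t$ and $x$ \cite{D,Li}. Its mass is $1$, its momentum is $0$, its energy is at most $3$, and $H(h)\le H(F_0)$. Thus $h=\mu_\Theta$ with $\Theta\in[\Theta_0,1]$.
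\end{proof}

\section{Boundedness and convergence of the global solution}\label{s7}

We prove Theorem \ref{main} for the solution $F$ of Lemma \ref{exist}.

\smallskip
\emph{Step 1: boundedness.} By Lemma \ref{relax} and Theorem \ref{DG}, for each admissible $(\epsilon,L)$ there is an integer $\tau_0$ such that \eqref{van} and \eqref{bounds} hold with $\Theta=\Theta(\tau)$ for all integers $\tau\ge\tau_0$. Fix one admissible pair and let $T=\tau_0+1$. This proves (1).

If $H(F_0)\le H(\mu_1)+\eta_0$, the Csisz\'ar--Kullback inequality gives $\|f_n(t)-\mu_1\|_{L^1}\le2\sqrt{\eta_0}$ for all $t$ and all large $n$. For small $\eta_0$, Theorem \ref{DG} then applies with $\Theta=1$ and every $\tau\ge0$, so we may take $T=1$.

\smallskip
\emph{Step 2: the truncated equation.} Let $K=\mu_{\Theta_0}(0)+3\epsilon$, $\bar f_n=\min(f_n,K)$ and $g_n=f_n-\bar f_n$. Fix a compact interval $I\subset[T,\infty)$. By \eqref{van}, both $g_n$ and $1_{\{f_n>K\}}$ tend to zero in $L^1_{x,v}$, uniformly on $I$. Splitting at $|z|=R$ and using \eqref{X}, we find
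\[
\limsup_{n\to\infty}\int_{I\times\T}\omega\iint\Phi\,\big(1_{\{f_n>K\}}f_{n*}+g_n\bar f_{n*}\big)\le C_IR^{-2}
\]
for every $R\ge1$. So this integral tends to zero. Integrating \eqref{e0} at level $K$ shows that the corresponding $\Gamma^0$ tends to zero in $L^1(I)$ as well. Therefore
\begin{equation}\label{lim}
\TT\bar f_n=\omega Q(f_n,\bar f_n)+r_n,\qquad r_n=\Gamma^0-\omega K1_{\{f_n>K\}}S*f_n,
\end{equation}
and both terms of $r_n$ tend to zero in $L^1(I)$.

\smallskip
\emph{Step 3: the limit equation.} By \eqref{u3}, \eqref{lim} and Lemma \ref{avg}, the velocity averages of $\bar f_n$, and hence those of $f_n$, converge strongly in $L^1(I\times\T)$. For $\phi\in C_c^\infty(\R^3)$,
\[
\int\phi\,Q(f_n,\bar f_n)\,dv=\iint\bar f_n\,f_{n*}\,\ell_n,\qquad\ell_n(v,v_*)=\int B_n(\phi'-\phi)\,d\sigma .
\]
Define $\ell$ in the same way with $B$. The proof of \eqref{u3} shows that $v_*\mapsto\ell(\cdot,v_*)\in L^1_v$ is continuous, that $\ell_n\to\ell$ in $L^1_v$ locally uniformly in $v_*$, and that $\|\ell_n\|_{L^1_v}\le C\jp{v_*}^\nu$. With the energy bound, it follows that
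\[
\int f_{n*}\ell_n\,dv_*\to\int F_*\ell\,dv_*\quad\text{strongly in }L^1(I\times\T\times\R^3).
\]
Also $\omega\bar f_n\rightharpoonup F$ weakly-$*$ in $L^\infty$. We can therefore pass to the limit in \eqref{lim}, which proves (2). The absolute convergence follows from \eqref{u3} and $F\le K$.

\smallskip
\emph{Step 4: the temperature converges.} By the $H$ theorem, the inequality $\log y\le y-1$ and Lemma \ref{cv},
\[
\int Q(f_n,\bar f_n)\log\bar f_n\,dv\le\iiint B_ng_{n*}\bar f_n\log\frac{\bar f_n'}{\bar f_n}\le\int g_n\,(S*\bar f_n)\,dv .
\]
Multiply \eqref{lim} by $1+\log\bar f_n$. This factor is at most $1+\log K$, with equality on $\{f_n>K\}$, and $\Gamma^0\ge0$. By Step 2,
\[
H(\bar f_n(t_2))\le H(\bar f_n(t_1))+o(1)\quad\text{as }n\to\infty,
\]
uniformly for $t_1\le t_2$ in $I$. Let $\tau<\tau'$ be large integers. Take $t_2=t_1+\tau'-\tau$ and average over $t_1\in[\tau,\tau+2]$. The functional $H$ is bounded and uniformly continuous for the $L^1$ norm on the set $\{0\le h\le K,\ \int\jp v^2h\,dvdx\le4\}$. So Lemma \ref{relax} gives
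\[
\sup_{\tau'>\tau}H(\mu_{\Theta(\tau')})\le H(\mu_{\Theta(\tau)})+o(1)\quad\text{as }\tau\to\infty .
\]
Hence $H(\mu_{\Theta(\tau)})=-\frac32\log(2\pi e\,\Theta(\tau))$ converges, and $\Theta(\tau)\to\Theta_\infty\in[\Theta_0,1]$.

In \eqref{bounds} we may take $\epsilon$ arbitrarily small and $L$ arbitrarily large. This gives the two $L^\infty$ limits in (3). The energy bound then gives convergence in $L^1$, and (1) gives convergence in $L^q$. The proof of Theorem \ref{main} is complete. \qed

\end{document}
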